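\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{prop}[theorem]{\sc Proposition}
\newtheorem{lem}[theorem]{\sc Lemma}
\newtheorem{cor}[theorem]{\sc Corollary}
\newtheorem*{propagain}{\sc Proposition \ref{prop:identity}}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{\sc Definition}
\newtheorem{rem}[theorem]{\sc Remark}
\newtheorem{ex}[theorem]{\sc Example}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\That}{\widehat{T}}
\newcommand{\op}[1]{\operatorname{#1}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\df}{def}

\title{Small dual varieties and pencils of tangent hyperplanes}
\author{Claude}
\date{Autonomous unpublished manuscript}

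\begin{document}
\maketitle

\begin{abstract}
We prove that a smooth complex projective variety of dual defect at least
five is a scroll. This bound is sharp. The proof compares a vector bundle with
its dual along a pencil of tangent hyperplanes.
Applications include Hartshorne's conjecture for varieties of defect at least
three, and the unconditional classification of smooth varieties that have the
same dimension as their duals. The latter also uses a symmetry
principle for contact circle actions due to Drobnjak and Uljarevi\'c.
\end{abstract}

\section{Introduction}

A long-standing problem in projective geometry asks how small the dual of a
smooth variety can be. The dual $X^\ast$ of a smooth variety $X\subset\PP^N$
consists of the hyperplanes tangent to $X$. It is usually a hypersurface, and
the number
\[ \df X:=N-1-\dim X^\ast \]
is called the (dual) defect of $X$. Projective bundles provide varieties of
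arbitrarily large defect. Other examples are scarce. The only known non-linear
ones of Picard number one come from the Grassmannians $\op{Gr}(2,2r+1)$, of
defect $2$, and the spinor variety $S_{10}\subset\PP^{15}$, of defect $4$, by
taking linear sections and isomorphic projections. Whether a larger defect can
occur outside of projective bundles has been unknown since the work of Ein
\cite{Ein1,Ein2}; see \cite{Tevelev,IR} for accounts of the problem.

There are many partial results. Ein showed that an $n$-fold with
$\df X\geqslant n/2$ is a projective bundle. Beltrametti, Fania and Sommese
\cite{BFS} reduced the problem to Fano manifolds of Picard number one, and the
homogeneous case is completely understood \cite{Snow}. To our knowledge, the
best general estimate is due to Ionescu and Russo \cite{IR}: apart from
projective bundles, $\df X\leqslant (n+2)/3$. No bound independent of $n$ seems
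to have been known.

We show that the spinor variety is extremal in all dimensions.

\begin{defn}
A smooth variety $X\subset \PP^N$ is a \emph{scroll} if it is a projective
bundle of positive relative dimension over a smooth variety (possibly a point)
whose fibres are linear subspaces of $\PP^N$.
\end{defn}

\begin{theorem}\label{thm:five}
Every smooth complex projective variety $X\subset\PP^N$ with
$\df X\geqslant 5$ is a scroll.
\end{theorem}

This follows from a more precise statement about the lines on $X$
(Theorem~\ref{thm:main}), which also has consequences in defects three and four.
Hartshorne \cite{Hartshorne} conjectured that a smooth variety of dimension $n$
and codimension $c$ is a complete intersection if $n>2c$. Non-linear complete
intersections have defect zero, so the conjecture predicts $n\leqslant 2c$ for
non-linear varieties of positive defect.

\begin{theorem}\label{thm:hartshorne}
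Let $X\subset\PP^N$ be smooth and non-linear, of dimension $n$ and codimension
$c$. If $\df X\geqslant 3$, then $n\leqslant c+5$ and $n\leqslant 2c$.
\end{theorem}

Zak \cite{Zak} proved that $\dim X^\ast\geqslant\dim X$ for smooth non-linear
$X$. Ein \cite{Ein1} classified the cases of equality under the assumption
$n\leqslant 2c$. We remove this assumption.

\begin{theorem}\label{thm:equal}
Let $X\subset\PP^N$ be smooth and non-linear. If $\dim X^\ast=\dim X$, then $X$
is a hypersurface, the Segre variety
$\PP^1\times\PP^{n-1}\subset\PP^{2n-1}$, the Grassmannian
$\op{Gr}(2,5)\subset\PP^9$, or the spinor variety $S_{10}\subset\PP^{15}$.
\end{theorem}

Zak's inequality, applied to both $X$ and $X^\ast$, and the formula for the
degree of the dual of a smooth hypersurface now give the following.

\begin{cor}
The smooth non-linear varieties with smooth dual are the quadric hypersurfaces
and the three other types of varieties in Theorem~\ref{thm:equal}.
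\end{cor}

One ingredient comes from symplectic topology. Drobnjak and Uljarevi\'c \cite{DU}
consider a circle action on the boundary of a Liouville domain whose boundary
twist is trivial. One turn around the circle identifies the homology relative
to the positive region with the homology relative to the negative region, up
to a shift. These two groups are also dual to each other, and the resulting
symmetry restricts the topology. Positive defect produces exactly this
situation, because a general pencil of hyperplane sections then has no
singular members. The link between such pencils and Hamiltonian loops is due to
Biran and Jerby \cite{BJ}.

For Theorem~\ref{thm:equal}, we apply the theorem of
\cite{DU}. For Theorems~\ref{thm:five} and~\ref{thm:hartshorne}, we use
a duality of vector bundles that resembles this symmetry but needs no Floer
theory. Along a pencil of
\emph{tangent} hyperplanes, the second fundamental form identifies a quotient
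bundle with the dual of a subbundle, shifted by the line bundle of degree one
on the pencil. The shift is visible in the second Chern character of the
variety of lines through a point. When the defect is at least five, that
variety has too little cohomology to accommodate it.

Several ingredients are borrowed. Self-duality along a single contact locus was
discovered by Ein \cite{Ein1}, and was exploited in $K$-theory by Nash
\cite{Nash}. Systems of quadrics of constant rank were related to dual
varieties by Ilic and Landsberg \cite{IL}. The study of defective varieties
through the lines through a general point follows \cite{IR}. The new step is to
let the tangent hyperplane move in a complete family and to keep track of the
twist. We do not classify the varieties of defect at most four, and we do not
prove Hartshorne's conjecture in defects one and two.

Section~\ref{sec:prel} collects the known results that we need.
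Section~\ref{sec:pencils} defines \emph{regular pencils} and shows that they
exist. The theorems above are deduced in Section~\ref{sec:app} from an identity
of Chern characters, which is established in Section~\ref{sec:chern}.

\section{Preliminaries}\label{sec:prel}

\subsection{Notation and conventions}

We work over $\CC$. Throughout, $X\subset\PP^N=\PP(V)$ is smooth and connected,
of dimension $n$, codimension $c$, degree $d$ and defect $k$. We write
$L=\OO_X(1)$ and $h=c_1(L)$. Projectivizations parametrize lines. Pull-backs of
bundles and of classes are usually denoted by the same symbols as the
originals. The defect does not change if $\PP^N$ is replaced by the linear span
of $X$, and an $f$-dimensional linear space has defect $f$. A vector bundle on
$\PP^1$ is nef if all its summands have non-negative degree. Quotients and
extensions of nef bundles are nef.

\subsection{Dual varieties}\label{sec:dual}

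The conormal variety of $X$ is
\[ Z:=\{(x,\xi)\in X\times\PP(V^\ast)\;|\;\xi\text{ is tangent to }X
\text{ at }x\}. \]
The first projection $p:Z\to X$ is a $\PP^{c-1}$-bundle, whose fibres we denote
by $Z_x$. The second projection $\pi:Z\to\PP(V^\ast)$ has image $X^\ast$. Let
$\zeta:=c_1(\pi^\ast\OO(1))$. By the biduality theorem and generic smoothness,
there is a dense open set $U\subset X^\ast$ over which $\pi$ is smooth and has
linear spaces of dimension $k$ as fibres. These fibres are the \emph{general
contact loci}.

If $z=(x,\xi)\in Z$, the section of $L$ defined by $\xi$ vanishes to second
order at $x$. Its Hessian $q_z$ is a symmetric form on $T_xX$. Together, these
forms give a morphism
\[ q:\op{Sym}^2p^\ast T_X\to p^\ast L\otimes\pi^\ast\OO(1). \]
The scheme $\pi^{-1}(\xi)$ is the singular scheme of the hyperplane section
$X\cap\xi$. Comparing Zariski tangent spaces, we see that
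\begin{equation}\label{eq:kernel}
dp:\ker d\pi_z\to\ker q_z\quad\text{is an isomorphism for every }z\in Z.
\end{equation}
In particular, the maximal rank of $q$ is $n-k$, and it is attained on
$\pi^{-1}(U)$. It is zero only if $X$ is linear.

We use the following results; see also \cite{Tevelev}.
\begin{enumerate}[(D1)]
\item\label{it:zak} If $X$ is non-linear, then $k\leqslant c-1$
\cite[Chapter~I]{Zak}.
\item\label{it:bfs} If $k>0$, there is a surjective morphism $X\to X'$ whose
general fibre $F$ has Picard number one and satisfies $\df F=k+\dim X'$
\cite{BFS}.
\item\label{it:plane} If $X$ contains an $m$-plane with trivial normal bundle
and $m>n/2$, then $X$ is a scroll with $m$-dimensional fibres
\cite[Theorem~1.7]{Ein2}.
\item\label{it:ein} The conclusion of Theorem~\ref{thm:equal} holds if
$n\leqslant 2c$ \cite[Theorem~4.5]{Ein1}.
\end{enumerate}

\subsection{Lines through a general point}\label{sec:lines}

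Let $\mathcal{L}_x\subset\PP(T_xX)$ be the scheme of lines in $X$ through $x$.
For general $x$, each such line $\ell$ has nef normal bundle. The scheme
$\mathcal{L}_x$ is then smooth, and its dimension at $\ell$ is
$\deg N_{\ell/X}=-K_X\cdot\ell-2$ (see \cite{Hwang}). A line through $x$ lies in
every hyperplane tangent at $x$. Hence $\mathcal{L}_x$ is contained in the
quadric $\{q_z=0\}$ for all $z\in Z_x$.

Let $Y$ be a connected component of $\mathcal{L}_x$, with hyperplane class $H$.
Its \emph{affine tangent bundle} is the subbundle
$\That\subset T_xX\otimes\OO_Y$ whose fibre at $[v]$ is the tangent space at
$v$ to the affine cone over $Y$. There is an Euler sequence
\begin{equation}\label{eq:euler}
0\to\OO_Y\to\That\otimes\OO_Y(1)\to T_Y\to0.
\end{equation}

\subsection{Submanifolds of small codimension}

The Barth--Larsen theorem \cite{Larsen} states that, for a smooth connected
variety $Y\subset\PP^M$ and any coefficient group, restriction is an
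isomorphism
\begin{equation}\label{eq:BL}
H^j(\PP^M)\cong H^j(Y)\qquad\text{for }j\leqslant 2\dim Y-M.
\end{equation}
For $X$, this is the range $j\leqslant n-c$. We also need Zak's theorem that a
non-degenerate $X$ with $n>\frac23(N-1)$ is linearly normal
\cite[Chapter~II]{Zak}.

\subsection{Boundary twists}\label{sec:twist}

Let $F$ be a Liouville domain whose Reeb flow is a free circle action on
$\partial F$. Cutting off the Hamiltonian of this flow gives a compactly
supported symplectomorphism of $F$, the boundary twist (or fibered Dehn twist).
We use \cite[Theorem~4.3]{DU} in the case where the positive region is empty:
\emph{if $c_1(F)=0$ and the boundary twist is trivial in
$\pi_0\op{Symp}_c F$, then there is an integer $m$ such that}
\begin{equation}\label{eq:symmetry}
\dim H_j(F;\ZZ_2)=\dim H_{m-j}(F;\ZZ_2)\qquad\text{for all }j\in\ZZ.
\end{equation}

Such domains arise from a general pencil of hyperplane sections of $X$, by
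removing a tubular neighbourhood of the base locus from a smooth member. The
boundary twist is then the total monodromy of the pencil, that is, the product
of the Dehn twists along the vanishing cycles \cite{Auroux}. If $k>0$, the
pencil has no singular members, so the boundary twist is trivial. The loop of
Hamiltonian diffeomorphisms behind this is the one studied in \cite{BJ}.

\section{Regular pencils of tangent hyperplanes}\label{sec:pencils}

In this section, $X$ is non-linear and $k>0$. In particular, $c\geqslant2$.

\begin{defn}
A \emph{regular pencil} at $x\in X$ is a line $B\subset Z_x$ that meets
$\pi^{-1}(U)$ and such that $q_z$ has rank $n-k$ for \emph{every} $z\in B$.
The kernels $K_z:=\ker q_z$ then form a subbundle
$K\subset T_xX\otimes\OO_B$ of rank $k$. We write $\Gamma:=\PP(K)$ for the
associated $\PP^{k-1}$-bundle over $B$, and $\tau:=c_1(\OO_B(1))$.
\end{defn}

\begin{ex}
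Let $X=\PP^1\times\PP^m$ with $m\geqslant2$, so that $k=m-1$. Then
$T_xX=\CC\oplus\CC^m$, and the Hessians are the quadratic forms
$(a,w)\mapsto a\cdot\xi(w)$, where $\xi$ is a non-zero linear form on $\CC^m$.
They all have rank two, so every line in $Z_x$ is a regular pencil.
\end{ex}

\begin{ex}\label{ex:spinor}
Let $X=S_{10}$, so that $k=4$. Then $T_xX=\Lambda^2\CC^5$ and
$\mathcal{L}_x=\op{Gr}(2,5)$. The Hessians are the Pl\"ucker quadrics
$\omega\mapsto u\wedge\omega\wedge\omega$ with $0\neq u\in\CC^5$. They all have
rank six, with kernel $u\wedge\CC^5$. Again, every line in $Z_x$ is a regular
pencil.
\end{ex}

\begin{lem}\label{lem:rank}
Let $\ell\subset Z$ be a line in a fibre of $\pi$. If $T_Z|_\ell$ is nef, then
$q$ has constant rank along $\ell$, equal to
$2\,(K_Z-p^\ast K_X)\cdot\ell$.
\end{lem}
\begin{proof}
The image of $d\pi:T_Z|_\ell\to\OO_\ell^{\oplus N}$ is a nef subsheaf of a
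trivial bundle, hence a trivial subbundle. Therefore $\ker d\pi$ is a subbundle
of $T_Z|_\ell$ of degree $-K_Z\cdot\ell$. By \eqref{eq:kernel}, it maps
isomorphically onto a subbundle of $T_X|_\ell$ which is the kernel of $q$ at
every point. The quotient $G$ of $T_X|_\ell$ by this subbundle has degree
$(K_Z-p^\ast K_X)\cdot\ell$. The form $q$ induces an isomorphism
$G\cong G^\ast\otimes\OO_\ell(1)$, so $\op{rank}G=2\deg G$.
\end{proof}

A general contact locus has trivial normal bundle in $Z$. Thus the lemma
applies to a line $\ell$ in it, and $-K_Z\cdot\ell=k+1$. We recover the
formulas of Landman and Ein:
\begin{equation}\label{eq:landman}
n=2s+k,\qquad -K_X\cdot\ell=s+k+1,
\end{equation}
for an integer $s\geqslant1$. We keep the notation $s$ from now on.

\begin{lem}\label{lem:exist}
If $X$ has Picard number one, there is a regular pencil at a general point of
$X$.
\end{lem}
\begin{proof}
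It suffices to show that the closed set $\{\op{rank}q<2s\}\subset Z$ has
codimension at least two. Indeed, for general $x$ it then has codimension at
least two in $Z_x$ (or misses $Z_x$), and a general line in $Z_x$ avoids it.

Suppose that this set contains a prime divisor $R$, and let $\ell$ be a line in
a general contact locus. Then $R\cdot\ell=0$, because $R$ is disjoint from
$\ell$. Numerical classes of divisors on $Z$ are spanned by $h$ and $\zeta$,
and we have $h\cdot\ell=1$ and $\zeta\cdot\ell=0$. Hence
$R\equiv\lambda\zeta$, and $\lambda>0$ because $R$ is non-zero and effective.

Put $e:=\dim X^\ast$, and let $Z_1\subset Z$ be the preimage of a general
linear subspace of codimension $e-1$ in $\PP(V^\ast)$. By Bertini's theorems,
$Z_1$ is smooth and irreducible of dimension $k+1$. It meets $R$, since
\[ R\cdot Z_1\cdot h^k=\lambda\,\zeta^eh^k=\lambda\deg X^\ast>0. \]
The Stein factorization of $\pi|_{Z_1}$ is a flat morphism onto a smooth curve
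whose general fibres are general contact loci. Every fibre $\Pi$ is therefore a
Cartier divisor in $Z_1$ with $h^k\cdot\Pi=1$. So $\Pi$ is irreducible and
reduced. As $p$ embeds it in $\PP^N$, it is a linear space.

Choose a line $\ell'$ that passes through a point of $R\cap Z_1$ and lies in
such a fibre $\Pi$. The normal bundles of $\Pi$ in $Z_1$ and of $Z_1$ in $Z$
are trivial on $\ell'$, so $T_Z|_{\ell'}$ is nef. Moreover, $\ell'$ is
numerically equivalent to $\ell$. By Lemma~\ref{lem:rank}, $q$ has rank $2s$ at
every point of $\ell'$. This is impossible, since $\ell'$ meets $R$.
\end{proof}

\begin{lem}\label{lem:component}
Let $B$ be a regular pencil at a general point $x$. The natural map
$\Gamma\to\PP(T_xX)$ takes values in a single component $Y$ of
$\mathcal{L}_x$. This component has dimension $s+k-1$, and
\begin{equation}\label{eq:BLY}
H^j(Y;\QQ)\cong H^j(\PP^{n-1};\QQ)\qquad\text{for }j\leqslant k-1.
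\end{equation}
\end{lem}
\begin{proof}
For general $z\in B$, the space $K_z$ is tangent to a general contact locus
through $x$. That locus is a linear subspace of $X$, so
$\PP(K_z)\subset\mathcal{L}_x$. Since $\Gamma$ is irreducible, all of it maps
into one component $Y$. By \eqref{eq:landman} and Section~\ref{sec:lines},
$Y$ is smooth of dimension $s+k-1$. Finally,
$2\dim Y-(n-1)=k-1$, so \eqref{eq:BL} applies.
\end{proof}

\section{Large defect and the topology of the variety of lines}\label{sec:app}

The main theorem rests on the following identity, whose proof is postponed to
Section~\ref{sec:chern}.

\begin{prop}\label{prop:identity}
Let $X$ be non-linear with $k>0$, let $B$ be a regular pencil at a general
point, and let $\That$ be the affine tangent bundle of the component $Y$ from
Lemma~\ref{lem:component}. Then
\[ 2\ch_2(\That)=c_1(\That)\cdot\tau\qquad\text{in }H^4(\Gamma;\QQ). \]
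\end{prop}

\begin{theorem}\label{thm:main}
Let $X$ be non-linear, of Picard number one, and with $k\geqslant3$. Let $Y$ be
the component of $\mathcal{L}_x$ determined by a regular pencil at a general
point $x$. Then $\ch_2(T_Y)$ is not a rational multiple of $H^2$. In
particular, $k\leqslant4$.
\end{theorem}
\begin{proof}
Regular pencils exist by Lemma~\ref{lem:exist}. Since $k\geqslant3$,
\eqref{eq:BLY} gives $c_1(\That)=-\delta H$ for some $\delta\in\QQ$. Suppose
that $\ch_2(T_Y)\in\QQ H^2$. By \eqref{eq:euler}, $\ch_2(\That)=\alpha H^2$ for
some $\alpha\in\QQ$, and Proposition~\ref{prop:identity} reads
\[ 2\alpha H^2+\delta H\tau=0\qquad\text{in }H^4(\Gamma;\QQ). \]
On a fibre $\PP^{k-1}$ of $\Gamma\to B$, we have $\tau=0$ and $H^2\neq0$. Hence
$\alpha=0$. Now multiply by $H^{k-2}$ and use $\int_\Gamma H^{k-1}\tau=1$ to
obtain $\delta=0$.

The line bundle $\det\That^\ast$ is the pull-back of the Pl\"ucker bundle under
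the Gauss map of $Y$. It is numerically trivial, so the Gauss map is constant
and $Y$ is a linear space. The lines parametrized by $Y$ thus sweep out a
linear space $\Lambda\subset X$ of dimension $m=s+k$.

Let $\ell\subset\Lambda$ be any line through $x$. The bundle
$N_{\Lambda/X}|_\ell$ is the quotient of the nef bundle $N_{\ell/X}$, of degree
$m-1$, by the bundle $N_{\ell/\Lambda}$, also of degree $m-1$. It is therefore
trivial. A bundle on a projective space that is trivial on all lines through
one point is trivial \cite[Theorem~I.3.2.1]{OSS}, so $N_{\Lambda/X}$ is
trivial. Since $2m=n+k>n$, (D\ref{it:plane}) shows that $X$ is a $\PP^m$-bundle
over a variety of dimension $s\geqslant1$. This contradicts the assumption on
the Picard number.

If $k\geqslant5$, then $H^4(Y;\QQ)=\QQ H^2$ by \eqref{eq:BLY}. The last
assertion follows.
\end{proof}

\begin{rem}
Example~\ref{ex:spinor} shows how the spinor variety escapes. There
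$Y=\op{Gr}(2,5)$. If $S$ and $Q$ are the tautological sub- and quotient
bundles, then $T_xX/\That=\Lambda^2Q$. This gives $c_1(\That)=-2H$ and
$\ch_2(\That)=-c_2(S)$, which is not a multiple of $H^2$. On $\Gamma$, the
bundle $S$ contains $\OO_B(-1)$, so $c_2(S)=\tau(H-\tau)=H\tau$. Both sides of
Proposition~\ref{prop:identity} are equal to $-2H\tau$.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{thm:five}]
Let $F$ be the general fibre of the morphism $X\to X'$ in (D\ref{it:bfs}). It
has Picard number one and defect $k+\dim X'\geqslant5$. By
Theorem~\ref{thm:main}, it is a linear space. Hence
\[ \dim F=\df F=k+n-\dim F, \]
that is, $\dim F=(n+k)/2>n/2$. A general fibre has trivial normal bundle, so
$X$ is a scroll by (D\ref{it:plane}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hartshorne}]
We may assume that $X$ is non-degenerate. Suppose that $n\geqslant c+6$. By
\eqref{eq:BL}, $X$ has Picard number one and $\ch_j(T_X)\in\QQ h^j$ for
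$j\leqslant3$. Lemma~\ref{lem:grr} below then gives $\ch_2(T_Y)\in\QQ H^2$,
contrary to Theorem~\ref{thm:main}. Thus $n\leqslant c+5$.

Now suppose that $n>2c$. Since $c\geqslant k+1\geqslant4$ by (D\ref{it:zak}),
the only possibility is $(n,c,k)=(9,4,3)$. In this case, \eqref{eq:BL} gives
$H^2(X;\ZZ)=\ZZ h$ and $H^4(X;\ZZ)=\ZZ h^2$, and \eqref{eq:landman} gives
$K_X=-7h$. A general linear section $\Sigma$ of dimension two is therefore a K3
surface.

By Zak's theorem, $X\subset\PP^{13}$ is linearly normal. All linear sections of
$X$ of dimension at least two have $H^1(\OO)=0$, so $\Sigma\subset\PP^6$ is
linearly normal too. Riemann--Roch gives $7=2+d/2$, hence $d=10$. On the other
hand, $c(T_\Sigma)$ is the restriction of $c(T_X)(1+h)^{-7}$, so $c_2(T_\Sigma)$
is an integer multiple of $h^2$. This means that $10$ divides $24$, which is
absurd.
\end{proof}

To deduce Theorem~\ref{thm:equal}, we must also treat defects one and two. Here
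we use the symmetry \eqref{eq:symmetry}.

\begin{lem}\label{lem:sphere}
Let $X$ be non-linear with $k>0$ and $n\geqslant2c$, and let $D$ be a general
hyperplane section. Then $H_\ast(X\setminus D;\ZZ_2)$ has total dimension at
most two. In particular, $\chi(X\setminus D)\in\{0,1,2\}$.
\end{lem}
\begin{proof}
Put $W:=X\setminus D$, and let $D'$ be a second general hyperplane section. The
pencil spanned by $D$ and $D'$ has smooth base locus and no singular members.
It therefore exhibits $W$ as a locally trivial fibration over $\CC$ with fibre
$D'\setminus D$. Thus $W$ is homotopy equivalent to the Liouville domain
$F\subset D'$ of Section~\ref{sec:twist}, whose boundary twist is trivial.

Since $n-c\geqslant2$, the class $c_1(T_{D'})$ is an integer multiple of $h$ by
\eqref{eq:BL} and adjunction. Hence $c_1(F)=0$, and \eqref{eq:symmetry} holds.
The integer $m$ there must be the top degree in which $F$ has homology. As
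$D'\setminus D$ is affine, $m\leqslant n-1$.

Consider the Gysin sequence with $\ZZ_2$ coefficients,
\[ H^{j-2}(D)\to H^j(X)\to H^j(W)\to H^{j-1}(D)\to H^{j+1}(X). \]
For $0<j<n-c$, the first map is surjective and the last map is injective, by
\eqref{eq:BL} for $X\subset\PP^N$ and $D\subset\PP^{N-1}$. So $H^j(W)=0$ in this
range. If $W$ had homology in a degree $0<j<m$, the symmetry would give both
$j\geqslant n-c$ and $m-j\geqslant n-c$. Then $m\geqslant2n-2c\geqslant n$, a
contradiction. Only the degrees $0$ and $m$ remain, and the homology is
one-dimensional in each of them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equal}]
The hypothesis means that $k=c-1$. By (D\ref{it:ein}), it is enough to rule out
the case where $c\geqslant2$ and $n>2c$. In that case,
Theorem~\ref{thm:hartshorne} gives $c\in\{2,3\}$. Since
$2s=n-c+1\geqslant c+2$, it follows that
\begin{equation}\label{eq:cs}
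2\leqslant c\leqslant s,\qquad 2s+c=n+1.
\end{equation}

Let $E:=N_{X/\PP^N}\otimes L^{-1}$, and let $J$ be the bundle of $1$-jets of
$L$. Then $Z=\PP(E^\ast)$, and there are exact sequences
\begin{gather*}
0\to E^\ast\to V^\ast\otimes\OO_X\to J\to0,\\
0\to\OO_X\to J\to\Omega^1_X(\log D)\otimes L\to0.
\end{gather*}
The map $\OO_X\to J$ is the $1$-jet of an equation of the general hyperplane
section $D$.

For $i<c$, we have $2i\leqslant 2s-2<n-c$, so $c_i(E)=a_ih^i$ with $a_i\in\QQ$
by \eqref{eq:BL}. The self-intersection formula $c_c(E\otimes L)=dh^c$ shows
that the same is true for $i=c$, and that $\sum_i a_i=d$. Put
\[ A(t):=\sum_{i=0}^c(-1)^ia_it^i=\prod_{i=1}^c(1-z_it),\qquad z_i\in\CC. \]
Then $A(-1)=d$ and $c(J)=1/A(h)$. Moreover, $c_1(E)=c_1(J)=K_X+(n+1)h$. By
\eqref{eq:landman}, this gives
\begin{equation}\label{eq:sum}
z_1+\dots+z_c=s.
\end{equation}

We have $c_j(J)=p_\ast\zeta^{c-1+j}$. This class vanishes for $j>2s$, because
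$\dim X^\ast=c-1+2s$. Since $h^n\neq0$, the series $1/A(t)$ agrees modulo
$t^{n+1}$ with a polynomial $M(t)$ of degree at most $2s$. By \eqref{eq:cs},
the product $AM$ has degree at most $n+1$. Hence
\[ A(t)M(t)=1+\lambda t^{n+1} \]
for some $\lambda\in\QQ$. We have $\lambda\neq0$, since $A$ is not constant.
In particular, $A$ has degree exactly $c$.

The second exact sequence and the logarithmic Gauss--Bonnet formula give
\[ \chi(X\setminus D)=(-1)^n\int_Xc_n\bigl(\Omega^1_X(\log D)\bigr)
=\sum_j(-1)^j\int_Xc_j(J)\,h^{n-j}=d\cdot M(-1). \]
As $d=A(-1)$, this equals $1+(-1)^{n+1}\lambda$. Lemma~\ref{lem:sphere} now
yields $|\lambda|\leqslant1$. The numbers $1/z_i$ are roots of the separable
polynomial $1+\lambda t^{n+1}$, which is divisible by $A$. So the $z_i$ are
pairwise distinct and satisfy $|z_i|\leqslant1$. Since $c\geqslant2$, we get
$|z_1+\dots+z_c|<c\leqslant s$. This contradicts \eqref{eq:sum}.
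\end{proof}

\section{Chern characters}\label{sec:chern}

It remains to establish the identity used in Theorem~\ref{thm:main} and one
auxiliary lemma. We first repeat the statement of the identity.

\begin{propagain}
Let $X$ be non-linear with $k>0$, let $B$ be a regular pencil at a general
point, and let $\That$ be the affine tangent bundle of the component $Y$ from
Lemma~\ref{lem:component}. Then
\[ 2\ch_2(\That)=c_1(\That)\cdot\tau\qquad\text{in }H^4(\Gamma;\QQ). \]
\end{propagain}
\begin{proof}
Steps 1--3 identify one vector bundle on $\Gamma$ with a twisted dual of
another, and Step 4 compares their Chern characters. Write $T$ for the trivial
bundle on $\Gamma$ with fibre $T_xX$. A point of $\Gamma$ is a pair $(z,[v])$
with $z\in B$ and $0\neq v\in K_z$. The Hessians form a morphism
$q:\op{Sym}^2T\to\OO_B(1)$.

\textbf{Step~1} (A flag of bundles). By Lemma~\ref{lem:component}, the linear
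space $\PP(K_z)$ lies in $Y$ and passes through $[v]$. Therefore
$K_z\subset\That_{[v]}$. We obtain subbundles
\[ K\subset\That\subset T \]
on $\Gamma$, of ranks $k$, $s+k$ and $2s+k$.

\textbf{Step~2} (Isotropy). Let $w\in\That_{[v]}$, and choose a holomorphic arc
$\gamma$ in the cone over $Y$ with $\gamma(0)=v$ and $\gamma'(0)=w$. Since $Y$
lies in the quadric $\{q_z=0\}$, the function $q_z(\gamma,\gamma)$ vanishes
identically. Differentiating twice at $0$ gives
\[ q_z(w,w)+q_z(v,\gamma''(0))=0. \]
The second term is zero, because $v\in K_z$. Hence $\That$ is isotropic for $q$.

\textbf{Step~3} (Duality). The pencil is regular, so $q$ is non-degenerate on
$T/K$ at every point of $\Gamma$. The isotropic subbundle $\That/K$ has rank
$s$, which is half the rank of $T/K$. It therefore equals its own orthogonal
complement, and $q$ induces an isomorphism
\begin{equation}\label{eq:duality}
T/\That\;\cong\;(\That/K)^\ast\otimes\OO_B(1).
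\end{equation}

\textbf{Step~4} (Comparison). The bundle $T$ is trivial, so the left-hand side
of \eqref{eq:duality} has second Chern character $-\ch_2(\That)$. The bundle
$K$ and the class $\tau$ come from the curve $B$. Thus $\ch_2(K)$,
$c_1(K)\tau$ and $\tau^2$ all vanish, and the right-hand side has second Chern
character
\[ \ch_2(\That/K)-c_1(\That/K)\,\tau+\frac{s}{2}\,\tau^2
=\ch_2(\That)-c_1(\That)\,\tau. \]
Equating the two expressions proves the proposition.
\end{proof}

The last lemma was needed for Theorem~\ref{thm:hartshorne}. It is a special
case of a formula of Araujo and Castravet \cite{AC}, and we include the short
argument.

\begin{lem}\label{lem:grr}
Let $Y$ be a component of $\mathcal{L}_x$, where $x\in X$ is general. If
$\ch_j(T_X)\in\QQ h^j$ for $j\leqslant3$, then $\ch_2(T_Y)\in\QQ H^2$.
\end{lem}
\begin{proof}
Let $f:\mathcal{U}\to Y$ be the universal line, with evaluation map
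$\op{ev}:\mathcal{U}\to X$. It is the projectivization of an extension of
$\OO_Y(-1)$ by $\OO_Y$. Hence $c_1(T_f)=2h-H$ and $f_\ast h^j=H^{j-1}$ for
$j\geqslant1$. The section $\sigma$ that is contracted to $x$ has class $h-H$.

By deformation theory, $T_Y$ is the direct image of
$(\op{ev}^\ast T_X/T_f)(-\sigma)$. The higher direct image vanishes, since all
lines through $x$ have nef normal bundle. The Grothendieck--Riemann--Roch
theorem gives
\[ \ch(T_Y)=f_\ast\Bigl(\bigl(\op{ev}^\ast\ch(T_X)-e^{2h-H}\bigr)\,
e^{H-h}\,\op{td}(T_f)\Bigr). \]
By assumption, the degree three part of the class inside $f_\ast$ is a
homogeneous polynomial in $h$ and $H$. Its push-forward is a multiple of $H^2$.
\end{proof}

\end{document}
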